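\documentclass[letterpaper,11pt]{article}
\usepackage{theorem,amsmath,amssymb}
\theoremstyle{change}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\SSS}{{\mathfrak S}}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newenvironment{proof}{\vspace{1ex}\noindent{\it Proof.} }{\qed\vspace{2ex}}
\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{corollary}[lemma]{Corollary.}
\newtheorem{proposition}[lemma]{Proposition.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf\Large Mass equidistribution for Fourier--Jacobi coefficients}

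\vspace{3ex}
\begin{minipage}{75ex}
\small {\sc Abstract.} We prove quantum unique ergodicity, in the index aspect, for the Fourier--Jacobi coefficients of Siegel cusp forms of large degree. The mass of the $m$-th coefficient equidistributes on the universal abelian variety as $m\to\infty$, with a power saving and almost down to the Planck scale $m^{-1/2}$. Its density is given by local factors. The cusp form need not be a lift or a Hecke eigenform, and no hypothesis on $L$-functions is used. As an application, a cusp form is determined by the restriction of one Fourier--Jacobi coefficient of large index to one abelian variety.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}
A Siegel cusp form $F$ of degree $n$ and weight $k$ for $\Gamma=\Sp_{2n}(\Z)$ has the expansions
\begin{equation}\label{FJ}
 F(Z)=\sum_{T>0}a(T)\,e(\Tr\,TZ)=\sum_{m\geq1}\phi_m(\tau,z)\,e(m\tau'),\qquad Z=\begin{bmatrix}\tau'&{}^tz\\z&\tau\end{bmatrix}.
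\end{equation}
The Jacobi form $\phi_m$ is a section of a line bundle on the universal abelian variety $\mathcal X$ of relative dimension $n-1$. On each fibre it is a theta function of order $2m$. We ask how large $\phi_m$ is, and where on $\mathcal X$ its mass lies.

For a Saito--Kurokawa lift, the Maass relations express $\phi_m$ as the image of $\phi_1$ under an explicit operator \cite{EZ}. Pitale, Saha and Schmidt \cite{PSS} traced these relations to identities between local Bessel functions, and showed that the identities characterize certain non-tempered representations. Thus no such description of $\phi_m$ is available for a general cusp form. Nevertheless, one expects its analytic consequences to persist. The best known instance is Kohnen's conjecture \cite{Ko} that $\|\phi_m\|^2\ll m^{k-1+\varepsilon}$. It holds on average by the Rankin--Selberg method \cite{KSk,Ya}, and for Saito--Kurokawa and Ikeda lifts by \cite{KSe,KP}. For arbitrary forms of degree $2$, Wang and Yi \cite{WY} recently obtained the exponent $k-2/3+\varepsilon$. The connection between these norms and central $L$-values is studied in \cite{PPSS}.

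The location of the mass is a finer question. For the form $F$ itself, in the weight aspect, mass equidistribution was proved for eigenforms of degree $1$ by Holowinsky and Soundararajan \cite{HS}, and for Saito--Kurokawa lifts, under GRH, by J\"a\"asaari, Lester and Saha \cite{JLS}. Both proofs have to bound shifted convolution sums. They do so through a special structure of the Fourier coefficients: multiplicativity in one case, the Maass relations and Waldspurger's formula in the other.

In this paper we settle the question for $\phi_m$ in large degree, with no such structure. Theorem \ref{main} says that the invariant square norm of $\phi_m$, averaged over fibre cubes of side $m^{-1/2+\varepsilon}$, is asymptotic in $L^1(\mathcal X)$ to the constant
$$
 \frac{(4\pi)^k}{\Gamma(k)}\,\SSS_F(m)\,m^{k-1}.
$$
For a Hecke eigenform, $\SSS_F(m)$ is $\langle F,F\rangle$ times a product of local densities. It follows that the normalized mass of $\phi_m$ converges to the uniform measure as $m$ runs through \emph{all} positive integers, and that no mass escapes (Corollary \ref{que}). Integrating over $\mathcal X$ recovers Kohnen's bound in these degrees.

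The degree has to exceed an absolute constant, which is effective but very large. In particular, we do not reach degree $2$, and we prove nothing in the weight aspect.

The proof has to find cancellation in the sums $\sum_T a(T+S)\overline{a(T)}$ in which one diagonal entry of $T$ equals $m$. By reduction theory this condition becomes $T[v]=m$, where $T$ is a very small matrix and $v$ is a long vector. This suggests the circle method. The obstacle is that the shift $S$ is tied to $v$, essentially by $Sv=0$, so that for a typical $S$ there is no sum over $v$ left. We use positivity to relax the tie to the condition that $Sv$ be small. We then obtain a sum over parallelograms with sides $S$ and $\Delta$. If $\Delta$ has large rank, Weyl's inequality applies. If $S$ has large rank, few $v$ qualify. The remaining parallelograms are so few that a pointwise bound for $a(T)$ suffices. This requires a much larger saving over Hecke's bound than that of B\"ocherer and Kohnen \cite{BK}. We obtain it in Sect.~\ref{boundsec}, starting, as they do, from Jacobi forms of matrix index. On the major arcs we use the mixing argument of Venkatesh \cite{Ve}.

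\vspace{3ex}\noindent
{\bf Notation}

\vspace{2ex}\noindent
We write $e(x)=e^{2\pi ix}$ and $Q[x]={}^txQx$. The letters $T,S,\Delta$ denote half-integral symmetric matrices. Inequalities between real symmetric matrices refer to the associated quadratic forms. The symbol $\EE$ is the average over a finite set, and $e_1$ is the first standard basis vector.

Let $S_k(\Gamma)$ be the space of cusp forms. Petersson products $\langle\,,\rangle$ are taken with respect to invariant probability measures, so they do not depend on the congruence subgroup. For $Z=X+iY$ we put $f(Z)=(\det Y)^{k/2}F(Z)$. This function is bounded, and in the proofs we scale $F$ so that $|f|\leq1$.

Implied constants may depend on $n$, $F$ and the parameters $\varepsilon,\eta$. Exponents called \emph{absolute} depend on none of these. For reduction theory we refer to \cite{Kl}.

\section{The mass of a Fourier--Jacobi coefficient}
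In \eqref{FJ}, write $\tau=x+iy\in\HH_{n-1}$ and $z=\tau\lambda+\kappa$ with $\lambda,\kappa\in\R^{n-1}$. The function
$$
 |\phi_m|_*^2=|\phi_m(\tau,z)|^2(\det y)^ke^{-4\pi m\,y[\lambda]}
$$
is invariant under the Jacobi modular group. We regard functions on $\mathcal X$ as functions on the set $\Omega$ where $\tau$ lies in Siegel's fundamental domain and $(\lambda,\kappa)\in(\R/\Z)^{2n-2}$. Let $\mu$ be the probability measure on $\Omega$ proportional to $(\det y)^{-n}dx\,dy\,d\lambda\,d\kappa$. Put
$$
 D_m=\frac{\Gamma(k)}{(4\pi)^k}\,m^{1-k}\,|\phi_m|_*^2.
$$
For $0<\rho\leq1$, let $A_\rho$ be the operator that averages a function over the centered cube of side $\rho$ in the variables $(\lambda,\kappa)$.

For $q\geq1$ let $\mathcal T_q$ be the Hecke operator of the double coset $\Gamma\,\diag(q,1_{n-1},q^{-1},1_{n-1})\,\Gamma$, divided by the number of its single cosets. These operators are self-adjoint, commute, and are multiplicative in $q$. We define
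\begin{equation}\label{Sdef}
 \SSS_F(m)=\sum_{q\geq1}\ \sum_{\substack{a\bmod q\\(a,q)=1}}e(-am/q)\,\langle\mathcal T_qF,F\rangle.
\end{equation}

\begin{theorem}\label{main}
For every $0<\varepsilon<1/2$ there are $n_0$ and $\delta>0$ such that the following hold for all $n\geq n_0$ and all $F\in S_k(\Gamma)$.
\begin{enumerate}
 \item The series \eqref{Sdef} converges absolutely and uniformly in $m$. If $F\neq0$ and $k\geq n/2+3$, then $\SSS_F(m)\asymp1$ for all $m\geq1$.
 \item For all $m\geq1$ and $m^{-1/2+\varepsilon}\leq\rho\leq1$,
 $$
  \int_\Omega\big|A_\rho D_m-\SSS_F(m)\big|\,d\mu\ll m^{-\delta}.
 $$
\end{enumerate}
\end{theorem}

\begin{corollary}[Mass equidistribution]\label{que}
There is an absolute constant $n_0$ with the following property. Let $n\geq n_0$, $k\geq n/2+3$ and $0\neq F\in S_k(\Gamma)$. Then $\phi_m\neq0$ for all large $m$, and for every bounded continuous function $\psi$ on $\mathcal X$,
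$$
 \lim_{m\to\infty}\frac{\int\psi\,|\phi_m|_*^2\,d\mu}{\int|\phi_m|_*^2\,d\mu}=\int\psi\,d\mu.
$$
\end{corollary}
\begin{proof}
Take $\varepsilon=1/4$ and $\rho=m^{-1/4}$. By the theorem, $\int D_m\,d\mu=\SSS_F(m)+o(1)\asymp1$. If $\psi$ has compact support, then $A_\rho\psi\to\psi$ uniformly. Hence
$$
 \int\psi D_m\,d\mu=\int\psi\,A_\rho D_m\,d\mu+o(1)=\SSS_F(m)\int\psi\,d\mu+o(1).
$$
Since the limit is a probability measure, the convergence extends to bounded continuous $\psi$.
\end{proof}

We will prove the theorem by means of a generating function. For $M\in[m,2m]$, let $\tau'=x'+i(y[\lambda]+1/M)$ in \eqref{FJ}, so that $\det Y=\det y/M$. For $\alpha\in\R$ define a function on $\Omega$ by
\begin{equation}\label{Xidef}
 \Xi_M(\alpha)=\int_0^1f(Z+\alpha\,e_1{}^te_1)\,\overline{f(Z)}\,dx'=M^{-k}\sum_{l\geq1}e^{-4\pi l/M}\,|\phi_l|_*^2\,e(l\alpha).
\end{equation}
Then $|\Xi_M(\alpha)|\leq1$, and
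\begin{equation}\label{circle}
 M^{-k}e^{-4\pi m/M}\,|\phi_m|_*^2=\int_0^1\Xi_M(\alpha)\,e(-m\alpha)\,d\alpha.
\end{equation}

\section{Positive definite forms}
On positive definite real $n\times n$ matrices we use the invariant measure $d^*Q=(\det Q)^{-(n+1)/2}dQ$. Let $\mathcal F$ be the set of Minkowski reduced $Q$. If $Q\in\mathcal F$ has diagonal entries $t_1\leq\dots\leq t_n$, then $Q\asymp\diag(t_1,\dots,t_n)$. We put
$$
 d=(\det Q)^{1/n},\qquad h=h(Q)=\prod_{i=1}^n\max(1,d/t_i)^{1/2}.
$$
Since $t_1\cdots t_n\asymp d^n$, we have
\begin{equation}\label{trange}
 d\,h^{-2}\leq t_i\ll d\,h^2.
\end{equation}
The function $h$ and the next lemma are familiar from Sect.~3 of \cite{EMM}.

\begin{lemma}\label{geom}
\begin{enumerate}
 \item Let $Q\in\mathcal F$ and $R>0$. An affine subspace of dimension $l$ contains $\ll h(Q)\max(1,R/d)^{l/2}$ points $v\in\Z^n$ with $Q[v]\leq R$.
 \item For $0\leq s<n$, the integral of $h(Q)^s\,d^*Q$ over $\{Q\in\mathcal F:D\leq\det Q\leq2D\}$ is finite and independent of $D$.
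\end{enumerate}
\end{lemma}
\begin{proof}
A point of the subspace is determined by a suitable set of $l$ coordinates, and $|v_i|\ll(R/t_i)^{1/2}$. This gives 1.

For 2, the part of $\mathcal F$ where each $t_i$ lies in a given dyadic interval has measure $\ll\prod_{i<j}(t_i/t_j)^{1/2}$. Let $t$ be the geometric mean of the $t_i$, and let $u_i=\sum_{l\leq i}\log(t/t_l)$. The last product equals $\exp(-\sum u_i)$. The sequence $u_i$ is concave with $u_0=u_n=0$, so $\sum u_i\geq\frac n2\max u_i$. As $h\asymp\exp(\frac12\max u_i)$, the sum over the dyadic intervals converges for $s<n$.
\end{proof}

On Siegel's fundamental domain in $\HH_l$ the imaginary part is reduced and $\gg1_l$. The case $s=0$ of the lemma therefore shows that
\begin{equation}\label{detint}
 (\det{\rm Im}\,Z)^s\ \text{ is integrable there, for the invariant measure, if }s<(l+1)/2.
\end{equation}

Let $n=j+\ell$. Every positive definite $Q$ can be written uniquely as
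$$
 Q[(v_1,v_2)]=Q_1[v_1-\lambda v_2]+Q_2[v_2]\qquad(v_1\in\R^j,\ v_2\in\R^\ell),
$$
with a real $j\times\ell$ matrix $\lambda$. We then write $Q=(Q_1,\lambda,Q_2)$. In these coordinates
\begin{equation}\label{measure}
 d^*Q=(\det Q_1)^{\ell/2}(\det Q_2)^{-j/2}\,d^*Q_1\,d\lambda\,d^*Q_2.
\end{equation}
For a function $\Phi\geq0$ and a measurable set $\mathcal R$ we have
\begin{equation}\label{fold}
 \int_{\mathcal R}\Phi(Q)\,d^*Q\leq\int_{\mathcal F}\ \sum_{\substack{\gamma\in\GL_n(\Z)\\Q[\gamma]\in\mathcal R}}\Phi(Q[\gamma])\,d^*Q.
\end{equation}
Two matrices $\gamma$ with the same first $j$ columns differ by a right factor $\left[\begin{smallmatrix}1&\Lambda\\0&U\end{smallmatrix}\right]$. This factor sends $(Q_1,\lambda,Q_2)$ to $(Q_1,\lambda U-\Lambda,Q_2[U])$. In our sets $\mathcal R$ the entries of $\lambda$ will lie in $[0,1)$. Hence the number of $\gamma$ in \eqref{fold} with given first $j$ columns is at most the number of possible $U$.

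Finally, let
$$
 b_Q(T)=(\det Q)^{-k/2}\,a(T)\,e^{-2\pi\Tr(TQ^{-1})}
$$
be the Fourier coefficients of $X\mapsto f(X+iQ^{-1})$. For $\gamma\in\GL_n(\Z)$,
\begin{equation}\label{bprops}
 \sum_T|b_Q(T)|^2\leq1,\qquad b_{Q[\gamma]}(T[\gamma])=(\det\gamma)^k\,b_Q(T).
\end{equation}
If $Q\leq Q'\leq2Q$, then $|b_Q(T)|\ll|b_{Q'}(T)|$.

\section{A bound for Fourier coefficients}\label{boundsec}
Hecke's bound is the statement $|b_Q(T)|\leq1$. We show that, in large degree and for $Q$ not too far into the cusp, any fixed power of $\det Q$ can be saved.

\begin{proposition}\label{point}
Let $\ell\geq12$ be an integer and $n\geq\ell^2$. For $Q\in\mathcal F$ with $D=\det Q\geq1$, and for all $T$,
$$
 |b_Q(T)|^2\ll h(Q)^{2n}\,D^{1/2-\ell/5}.
$$
\end{proposition}
\begin{proof}
We may assume $T>0$. Put $j=n-\ell$, write $Q=(Q_1,\lambda_0,Q_2)$, and let $T_1$ be the upper left $j\times j$ block of $T$. The positive definite half-integral matrices with this block have the form $T'=(T_1,\nu,T_2')$, where $2T_1\nu$ is integral. For fixed $T_2'$, the coefficient $a(T')$ depends only on $\nu$ modulo $1$. For $P=(P_1,\lambda,y^{-1})$,
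\begin{equation}\label{trace}
 \Tr(T'P^{-1})=\Tr(T_1P_1^{-1})+\Tr\big((T_2'+T_1[\nu-\lambda])\,y\big).
\end{equation}
Define
$$
 N(P)=\sum_{T'_1=T_1}|b_P(T')|^2,\qquad\Sigma(y)=(\det y)^{k-j/2}\sum_{\nu\bmod1}\sum_{T_2'}|a(T')|^2e^{-4\pi\Tr(T_2'y)}.
$$
By \eqref{trace} and a Gaussian integral,
\begin{equation}\label{gauss}
 \int_{[0,1)^{j\ell}}N(P_1,\lambda,y^{-1})\,d\lambda=2^{-j\ell}(\det P_1)^{-k}e^{-4\pi\Tr(T_1P_1^{-1})}(\det T_1)^{-\ell/2}\,\Sigma(y).
\end{equation}

We first use the modularity of the Fourier--Jacobi coefficient of index $T_1$. By its theta decomposition \cite{Zi}, the function
$$
 H(\tau)=(\det{\rm Im}\,\tau)^{k-j/2}\sum_{\nu\bmod1}\Big|\sum_{T_2'}a(T')\,e(\Tr\,T_2'\tau)\Big|^2
$$
on $\HH_\ell$ is invariant under $\Sp_{2\ell}(\Z)$. Its average over the real part is $\Sigma$. Put $y_0=Q_2^{-1}$ and choose $x_0$ with $\Sigma(y_0)\leq H(x_0+iy_0)$. Move $x_0+iy_0$ to a point $\tau=x+iy$ of Siegel's fundamental domain. For fixed $\nu$, the matrix $T_2'$ runs over the positive definite elements of a translate of the lattice of half-integral matrices. Since $y\gg1_\ell$, we have $\sum_{T_2'}e^{-2\pi\Tr(T_2'y)}\ll1$. The Cauchy--Schwarz inequality now gives
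\begin{equation}\label{raise}
 \Sigma(y_0)\leq H(\tau)\ll\Sigma(y/2).
\end{equation}
Each diagonal entry of $y^{-1}$ equals $y_0[c]+y_0^{-1}[x_0c+c']$ for some integral vector $(c,c')\neq0$. By \eqref{trange} and $d\geq1$, this is $\gg(dh^2)^{-1}$. As $y$ is reduced, we conclude that
\begin{equation}\label{yrange}
 1_\ell\ll y\ll dh^2\,1_\ell.
\end{equation}

By \eqref{trace},
$$
 |b_Q(T)|^2\leq(\det Q_1)^{-k}e^{-4\pi\Tr(T_1Q_1^{-1})}(\det Q_2)^{-j/2}\,\Sigma(y_0).
$$
Since $Q$ is reduced, $(\det Q_2)^{-j/2}\ll(\det Q_1)^{-\ell/2}$. Also, $\det(T_1Q_1^{-1})^{\ell/2}e^{-2\pi\Tr(T_1Q_1^{-1})}\ll1$. Thus \eqref{raise} and \eqref{gauss} yield
\begin{equation}\label{thick}
 |b_Q(T)|^2\ll\int_{[0,1)^{j\ell}}N(2Q_1,\lambda,2y^{-1})\,d\lambda\ll\frac1{{\rm vol}(\mathcal R)}\int_{\mathcal R}N(P)\,d^*P,
\end{equation}
where
$$
 \mathcal R=\{(P_1,\lambda,P_2):\ 2Q_1\leq P_1\leq4Q_1,\ \ \lambda\in[0,1)^{j\ell},\ \ 2y^{-1}\leq P_2\leq4y^{-1}\}.
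$$
Put $d'=(\det Q_1/\det y)^{1/n}$. Then $(\det P)^{1/n}\asymp d'$ on $\mathcal R$, and by \eqref{measure},
$$
 {\rm vol}(\mathcal R)\asymp(\det Q_1)^{\ell/2}(\det y)^{j/2}\asymp\prod_{i\leq j}(t_i/d')^{n/2}.
$$

Now apply \eqref{fold}. By \eqref{yrange}, the entries of $U$ are $\ll(dh^2)^{1/2}$. So the number of $\gamma$ with given first columns $\xi=(\xi_1,\dots,\xi_j)$ is $\ll(dh^2)^{\ell^2/2}\leq D^{1/2}h^n$. By \eqref{bprops}, $N(P[\gamma])$ is the sum of $|b_P(T')|^2$ over all $T'>0$ with $T'[\xi]=T_1$. The condition $P[\gamma]\in\mathcal R$ implies $P[\xi_i]\leq4t_i$.

Fix $P\in\mathcal F$ and $T'$, and choose the columns of $\xi$ in turn. They are linearly independent and $T'$ is invertible. Hence the equation $T'[\xi]=T_1$ confines $\xi_i$ to an affine subspace of dimension $n-i+1$. By part 1 of Lemma \ref{geom}, the number of $\xi$ is
$$
 \ll h(P)^j\prod_{i\leq j}\max(1,t_i/d')^{(n-i+1)/2}.
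$$
We sum over $T'$ by \eqref{bprops}, and integrate over $P$ by part 2 of Lemma \ref{geom}, noting that $j<n$. Then \eqref{thick} becomes
$$
 |b_Q(T)|^2\ll D^{1/2}h^n\prod_{i\leq j}\max(1,t_i/d')^{(n-i+1)/2}\,(t_i/d')^{-n/2}.
$$
Let $\sigma=d/d'$. Then $\sigma^n=\det Q_2\det y\gg d^\ell$, so that $\sigma\gg D^{\ell/n^2}\geq1$. Distinguishing the cases $t_i\geq d$ and $t_i<d$, we see that the $i$-th factor is $\ll\sigma^{-(i-1)/2}\max(1,d/t_i)^{n/2}$. The product is therefore $\ll h^n\sigma^{-j(j-1)/4}$. Our assumptions imply $j(j-1)/4\geq n^2/5$, and the proposition follows.
\end{proof}

\section{The minor arcs}
Fix $0<\eta<1/10$. We may assume that $m$ is large. Let $L=\lfloor m^{1/2-2\eta}\rfloor$, and let $\Pi$ be convolution in $\kappa$ with the product of Fej\'er kernels of order $L$. Thus $\Pi$ is an average of translations, and it annihilates all frequencies outside $[-L,L]^{n-1}$. Norms $\|\cdot\|_p$ of functions on $\Omega$ refer to $\mu$.

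\begin{proposition}\label{minor}
There is an $n_0(\eta)$ such that the following holds for $n\geq n_0(\eta)$. If $|\alpha-a/q|\leq q^{-2}$ with $(a,q)=1$ and $m^\eta\leq q\leq m^{1-3\eta}$, then
$$
 \int_m^{2m}\|\Pi\,\Xi_M(\alpha)\|_2^2\,\frac{dM}M\ll m^{-3}.
$$
\end{proposition}
Explicitly, we put
\begin{equation}\label{params}
 r=\lceil16/\eta\rceil,\qquad s=\lceil(36r+8)/\eta\rceil,\qquad\ell=10(18r+18s+21),\qquad n_0(\eta)=\ell^2.
\end{equation}
Note that $n\geq72/\eta$. For $\alpha$ as in the proposition and $v\in\Z^n$, define
$$
 \mathcal E(Q,v)=\sum_{S:\ Q^{-1}[Sv]\leq m^{1-2\eta}}\Big|\sum_Tb_Q(T+S)\,\overline{b_Q(T)}\,e(\alpha T[v])\Big|^2.
$$
The inner sums are the Fourier coefficients of the product of $f$ with a translate of $\bar f$. Hence $\mathcal E\leq1$. By \eqref{bprops}, we have $\mathcal E(Q[\gamma],v)=\mathcal E(Q,\gamma v)$. The next lemma is the main step of the paper.

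\begin{lemma}\label{key}
Let $Q\in\mathcal F$ satisfy $m^{1/2}\leq\det Q\ll m$ and $h(Q)\leq m^{8/n}$. Then
$$
 m^{-n/2}(\det Q)^{1/2}\sum_{Q[v]\leq2m}\mathcal E(Q,v)\ll m^{-4}.
$$
\end{lemma}
\begin{proof}
Put $B=m^{18/n}$ and $W=\lfloor m^{1/2-\eta}\rfloor$. Then $B\leq m^{\eta/4}$. By \eqref{trange}, $Q\ll m^{17/n}1_n$. Hence the sum of $|b_Q(T)|$ over the $T$ with an entry of size greater than $B$ is smaller than any power of $m$. We discard these terms, and write $b(T)$ for the truncated sequence. The associated trigonometric polynomial is bounded by $2$. All matrices $S,\Delta$ below have entries of size at most $2B$. By Proposition \ref{point},
\begin{equation}\label{maxb}
 \max_T|b(T)|^2\ll m^{17-\ell/10}=m^{-18r-18s-4}.
\end{equation}
A symmetric matrix is determined by any set of rows that forms a basis of its row space. So the number of our matrices of rank less than $l$ is
\begin{equation}\label{lowrank}
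 \ll B^{ln}=m^{18l}.
\end{equation}

Let $\mathcal V$ be the box of integral vectors with $|v_i|\leq C(m/t_i)^{1/2}$, where $C$ is a large constant. It has $\asymp m^{n/2}(\det Q)^{-1/2}$ elements, and its sides exceed $m^{1/2}/B\geq W$. It contains $v-w$ whenever $Q[v]\leq2m$ and $w\in\{1,\dots,W\}^n$. It therefore suffices to prove
\begin{equation}\label{goal}
 \EE_{v\in\mathcal V}\ \EE_{w\in\{1,\dots,W\}^n}\ \mathcal E(Q,v+w)\ll m^{-4}.
\end{equation}

If $S$ occurs in $\mathcal E(Q,v+w)$, then both $S(v+w)$ and $Sw$ have length $\ll BW$. Hence so does $Sv$. Let $\omega(u)=\exp(-|u|^2/(BW)^2)$ for $u\in\R^n$. By positivity,
\begin{align}
 \mathcal E(Q,v+w)&\ll\sum_S\omega(Sv)\Big|\sum_Tb(T+S)\,\overline{b(T)}\,e(\alpha T[v+w])\Big|^2\nonumber\\
 &=\sum_\Delta K_v(\Delta)\,e(\alpha\Delta[v+w]),\label{expand}
\end{align}
where
$$
 K_v(\Delta)=\sum_{S,T}\omega(Sv)\,b_\Delta(T+S)\,\overline{b_\Delta(T)},\qquad b_\Delta(T)=b(T+\Delta)\,\overline{b(T)}.
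$$
The weights $K_v(\Delta)$ do not depend on $w$. They are non-negative, because $\omega$ is a positive definite function. The identity \eqref{expand} with $\alpha$ replaced by $0$, together with Parseval's formula, shows that $\sum_\Delta K_v(\Delta)\leq16$. So the left side of \eqref{goal} is
\begin{equation}\label{split}
 \ll\max_{v}\ \max_{{\rm rank}\,\Delta\geq r}\big|\EE_w\,e(\alpha\Delta[v+w])\big|+\sum_{{\rm rank}\,\Delta<r}\EE_v\,K_v(\Delta).
\end{equation}

Consider the first term. Let $\|t\|$ be the distance from $t$ to $\Z$. Weyl differencing gives
$$
 \big|\EE_w\,e(\alpha\Delta[v+w])\big|^2\leq W^{-2n}\sum_{|w'|_\infty<W}\ \prod_{i=1}^n\min\big(W,\|\alpha(2\Delta w')_i\|^{-1}\big).
$$
Choose an invertible $r\times r$ submatrix of $\Delta$, with rows $I$ and columns $I'$. Bound the factors with $i\notin I$ by $W$, and fix the coordinates of $w'$ outside $I'$. The remaining coordinates are determined by the integers $(2\Delta w')_i$, $i\in I$, which are $\ll BW$. By the standard estimate for such sums (see Chapter 2 of \cite{Va}), the right side is
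$$
 \ll\Big(W^{-2}\sum_{|t|\ll BW}\min(W,\|\alpha t\|^{-1})\Big)^r\ll\Big(B\Big(\frac1q+\frac1W+\frac q{W^2}\Big)\log m\Big)^r\ll m^{-r\eta/2}\leq m^{-8}.
$$

For the second term in \eqref{split}, suppose first that $S$ has rank at least $s$. Choose an invertible $s\times s$ submatrix, and fix the coordinates of $v$ outside its columns. The other $s$ coordinates are determined by $s$ entries of $Sv$, which lie in $\frac12\Z$. Hence
$$
 \EE_v\,\omega(Sv)\ll\Big(\frac{BW}{m^{1/2}/B}\Big)^s\leq m^{-s\eta/2}\leq m^{-18r-4}.
$$
Since $\sum_T|b_\Delta(T)|\leq1$, all these $S$ together contribute $\ll m^{-18r-4}$ to $\EE_vK_v(\Delta)$. Each of the remaining $S$ contributes at most $\max|b_\Delta|\leq\max|b|^2$. By \eqref{maxb} and \eqref{lowrank}, their total is also $\ll m^{-18r-4}$. Summing over $\Delta$ with \eqref{lowrank}, we obtain \eqref{goal}.
\end{proof}

\noindent{\it Proof of Proposition \ref{minor}.}
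By \eqref{detint} with exponent $n/3$, the part of $\Omega$ where $\det y>m^{9/n}$ has measure $\ll m^{-3}$. We discard it, using $|\Pi\,\Xi_M|\leq1$. On the rest, $1_{n-1}\ll y\ll m^{9/n}1_{n-1}$.

For the point $Z$ in \eqref{Xidef} we have $Y^{-1}=Q=(M,{}^t\lambda,y^{-1})$, with $j=1$. The integral over $x'$ selects those frequencies $S$ for which $Se_1=(0,\nu/2)$ with $\nu\in\Z^{n-1}$. Since ${\rm Re}\,z=x\lambda+\kappa$, the vector $\nu$ is the frequency in $\kappa$. If it survives the application of $\Pi$, then
$$
 Q^{-1}[Se_1]=y[\nu]/4\ll m^{9/n}L^2,
$$
which is at most $m^{1-2\eta}$ for large $m$. We extend the range of $x$ to a full period. Parseval's formula gives $\iint|\Pi\,\Xi_M(\alpha)|^2dx\,d\kappa\leq\mathcal E(Q,e_1)$.

By \eqref{measure}, the measure in the remaining variables satisfies
$$
 (\det y)^{-n}\,dy\,d\lambda\,\frac{dM}M\ll m^{-n/2}(\det Q)^{1/2}\,d^*Q.
$$
We apply \eqref{fold}. As $y$ is reduced, only $O(1)$ matrices $\gamma$ have a given first column $v$. The quantity in the proposition is therefore
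$$
 \ll m^{-3}+\int\limits_{\substack{Q\in\mathcal F\\m^{1/2}\leq\det Q\ll m}}m^{-n/2}(\det Q)^{1/2}\sum_{Q[v]\leq2m}\mathcal E(Q,v)\,d^*Q.
$$
The integrand is always $\ll h(Q)$, by part 1 of Lemma \ref{geom}. If $h(Q)>m^{8/n}$, this is at most $m^{-4}h(Q)^{1+n/2}$. Otherwise Lemma \ref{key} applies. By part 2 of Lemma \ref{geom}, the integral is $\ll m^{-4}\log m$.\qed

\section{The major arcs}
On the major arcs no smoothing is needed, and any degree $n\geq2$ is allowed. What matters is that the exponents do not depend on $n$.

We use the following quantitative form of property (T); see \cite{Co,Oh}. There is an absolute $c\in(0,1)$ such that, in every unitary representation $\pi$ of $\Sp_4(\R)$ without non-zero fixed vectors,
\begin{equation}\label{mixing}
 |\langle\pi(g)u,u\rangle|\ll\|g\|^{-c}\,\mathcal S(u)^2
\end{equation}
for all smooth vectors $u$. Here $\mathcal S$ is a Sobolev norm of absolute order.

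\begin{proposition}\label{major}
There is an absolute $c_1\in(0,1/20)$ such that, for $(a,q)=1$, $q\leq m^{c_1}$, $|\beta|\leq m^{c_1-1}$ and $M\in[m,2m]$,
$$
 \big\|\,\Xi_M(a/q+\beta)-\langle\mathcal T_qF,F\rangle\,(1-iM\beta/2)^{-k}\big\|_2\ll m^{-c_1}.
$$
\end{proposition}
\begin{proof}
Let $G=\Sp_{2n}(\R)$ and $\varphi(g)=(F|_kg)(i1_n)$. This function and its right derivatives are bounded. Let $\nn(t)\in G$ be translation by $t\,e_1{}^te_1$. The stabilizer $J$ of $e_1\in\R^{2n}$ is the Jacobi group, and it centralizes $\nn(\R)$. Put
$$
 \Psi(g)=\varphi\big(\nn(a/q)\,g\,\nn(M\beta)\big)\,\overline{\varphi(g)},\qquad\Gamma_q=\{\gamma\in\Gamma:\gamma e_1\equiv e_1\bmod q^2\}.
$$
Then $\Psi$ is left invariant under $\Gamma_q$. To see this, write $\nn(t)=1+tN$, so that $N^2=0$. For $\gamma\in\Gamma_q$ we have $N'=\gamma N\gamma^{-1}\equiv N\bmod q^2$. Thus $(1+\frac aqN)(1-\frac aqN')$ is integral, and $\nn(a/q)\gamma\,\nn(-a/q)\in\Gamma$.

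Let $\mathcal M$ be the mean of $\Psi$ on $\Gamma_q\backslash G$. Both $\varphi$ and $\varphi(\nn(a/q)\,\cdot\,)$ are lowest weight vectors of weight $k$ for the copy of $\SL_2(\R)$ containing $\nn(\R)$. The normalized matrix coefficient of such a vector at $\nn(t)$ is
\begin{equation}\label{gamma}
 (1-it/2)^{-k}=\frac{(4\pi)^k}{\Gamma(k)}\int_0^\infty u^{k-1}e^{-4\pi u}e(ut)\,du.
\end{equation}
Since $\nn(a/q)$ lies in the double coset defining $\mathcal T_q$, we find $\mathcal M=\langle\mathcal T_qF,F\rangle(1-iM\beta/2)^{-k}$.

Let $R=m^{1/10}$ and $\Psi_R(g)=R^{-1}\int_0^R\Psi(g\,\nn(t))\,dt-\mathcal M$. Take the standard copy of $\Sp_4(\R)$ containing $\nn(\R)$. By Moore's ergodicity theorem, it fixes only the constants in $L^2(\Gamma_q\backslash G)$. So \eqref{mixing} gives
\begin{equation}\label{PsiR}
 \|\Psi_R\|\ll R^{-c/2}(1+M|\beta|)^{C},
\end{equation}
with $C$ absolute and the $L^2$ norm taken for the probability measure.

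Put $\mathbf a=\diag(M^{-1/2},1_{n-1},M^{1/2},1_{n-1})$ and $\alpha=a/q+\beta$. For $g\in J$ and $Z=g\mathbf a\langle i1_n\rangle$, the integrand in \eqref{Xidef} is $\Psi(g\mathbf a)$. Right translation by $\nn(t)$ merely shifts $x'$ by $t/M$. Hence $\Xi_M(\alpha)-\mathcal M$ is the average of $\Psi_R(g\mathbf a)$ over $x'$, and
$$
 \|\Xi_M(\alpha)-\mathcal M\|_2^2\leq I:=\int_{(\Gamma\cap J)\backslash J}|\Psi_R(g\mathbf a)|^2\,dg,
$$
again for the probability measure.

We thicken this orbit. Identify $J\backslash G$ with $\R^{2n}\setminus\{0\}$ by $g\mapsto g^{-1}e_1$. Let $\theta=m^{-3/10}$, and let $\mathcal B$ be the ball of radius $\theta M^{1/2}$ about $M^{1/2}e_1$. Each of its points corresponds to a coset $J\mathbf au$ with $\|u-1\|\ll\theta$. Such a $u$ changes $\Psi_R$ by $\ll\theta(R+M|\beta|)^2\ll m^{-1/10}$. As $\Gamma\cap J\subset\Gamma_q$, unfolding gives
$$
 I\ll m^{-1/10}+\frac{[\Gamma:\Gamma_q]}{{\rm vol}(\mathcal B)}\int_{\Gamma_q\backslash G}|\Psi_R(g)|^2\,\#\{v\in e_1+q^2\Z^{2n}:g^{-1}v\in\mathcal B\}\,dg.
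$$
Let $Y_g$ be the imaginary part of a point of Siegel's domain equivalent to $g\langle i1_n\rangle$. After an integral change of basis, the form $|g^{-1}v|^2$ is $\asymp\diag(Y_g^{-1},Y_g)$. Since $\theta M^{1/2}\geq q^2$, the number of $v$ is $\ll q^{-4n}{\rm vol}(\mathcal B)(\det Y_g)^{1/2}$. Moreover $[\Gamma:\Gamma_q]\leq q^{4n}$, the function $\Psi_R$ is bounded, and $\det Y_g$ is integrable by \eqref{detint}. The Cauchy--Schwarz inequality gives $I\ll m^{-1/10}+\|\Psi_R\|$. By \eqref{PsiR}, this is $\ll m^{-2c_1}$ for a small absolute $c_1$.
\end{proof}

\section{The local densities}
We now fix $\eta=\min(c_1/10,\varepsilon/4)$ and assume $n\geq n_0(\eta)$. In this section we prove part 1 of Theorem \ref{main}.

\begin{lemma}\label{decay}
We have $\langle\mathcal T_qF,F\rangle\ll q^{-10}$.
\end{lemma}
\begin{proof}
For large $q$, take $m=\lfloor q^{1/\eta}\rfloor$ and $\alpha=1/q$. Then Propositions \ref{minor} and \ref{major} both apply. The operator $\Pi$ is a contraction that fixes constants. Hence $\langle\mathcal T_qF,F\rangle\ll m^{-c_1}+m^{-3/2}\ll q^{-10}$.
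\end{proof}

This proves the convergence of \eqref{Sdef}, and also $\SSS_F(m)\ll1$. For the lower bound we use a theorem of B\"ocherer and Das \cite{BD}: a non-zero $F\in S_k(\Gamma)$ with $k\geq n/2+3$ has a non-zero coefficient $a(T_0)$ with $T_0$ of odd squarefree discriminant. All we need is that $2T_0$ then has rank at least $4$ modulo every prime.

\begin{lemma}\label{positive}
If $k\geq n/2+3$, then $\SSS_F(m)\gg\langle F,F\rangle$, uniformly in $m\geq1$ and $F\in S_k(\Gamma)$.
\end{lemma}
\begin{proof}
The Hermitian form $F\mapsto\SSS_F(m)$ is diagonal in an orthogonal basis of eigenforms of the $\mathcal T_q$. So we may assume that $F$ is one of these, with eigenvalues $\omega_F(q)$. Then
$$
 \SSS_F(m)=\langle F,F\rangle\prod_p\sigma_p(m),\qquad\sigma_p(m)=\sum_{l\geq0}\omega_F(p^l)\sum_{\substack{a\bmod p^l\\(a,p^l)=1}}e(-am/p^l).
$$
By Lemma \ref{decay}, $\sigma_p(m)=1+O(p^{-9})$. It remains to bound each $\sigma_p(m)$ from below, uniformly in $m$.

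For a residue class $\mathcal C$ of half-integral matrices modulo $p^l$, let $F_{\mathcal C}$ be the part of the Fourier series of $F$ supported on $\mathcal C$. These are cusp forms of higher level. They transform by distinct characters under the translations by $p^{-l}{\rm Sym}_n(\Z)$, so they are orthogonal. Consequently
$$
 \langle F,F\rangle\,\sigma_p(m)=\lim_{l\to\infty}\sum_{a\bmod p^l}e(-am/p^l)\langle F|_k\nn(a/p^l),F\rangle=\lim_{l\to\infty}\ p^l\!\!\sum_{\mathcal C[e_1]\equiv m}\langle F_{\mathcal C},F_{\mathcal C}\rangle.
$$
The norm of $F_{\mathcal C}$ is invariant under the action of $\SL_n(\Z)$ on $\mathcal C$. We may therefore replace $e_1$ by a primitive vector $v$ modulo $p^l$, and average over $v$.

Keep only the classes with $\mathcal C\equiv T_0\bmod p$. The quadratic form $T_0$ modulo $p$ contains a hyperbolic plane, so $T_0[v]\equiv m\bmod p$ has a non-singular solution. By Hensel's lemma, $\mathcal C[v]\equiv m\bmod p^l$ has at least $p^{(l-1)(n-1)}$ primitive solutions. It follows that
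$$
 \langle F,F\rangle\,\sigma_p(m)\geq p^{1-n}\langle F_{\mathcal C_0},F_{\mathcal C_0}\rangle,
$$
where $\mathcal C_0$ is the class of $T_0$ modulo $p$. The right side is positive because $a(T_0)\neq0$.
\end{proof}

\section{Proof of the main theorem}
It remains to prove part 2 of Theorem \ref{main}. We may assume that $F\neq0$, so that $k\geq n/2\geq2$, and that $m$ is large.

Let $\mathfrak M\subset\R/\Z$ be the union of the disjoint intervals $|\alpha-a/q|\leq m^{3\eta-1}$ with $(a,q)=1$ and $q<m^\eta$. Its measure is $\ll m^{5\eta-1}$. By Dirichlet's approximation theorem with parameter $m^{1-3\eta}$, every $\alpha\notin\mathfrak M$ satisfies the hypothesis of Proposition \ref{minor}. Integrating that proposition over $\alpha$, we find an $M\in[m,2m]$ for which
$$
 \int_{\alpha\notin\mathfrak M}\|\Pi\,\Xi_M(\alpha)\|_2\,d\alpha\ll m^{-3/2}.
$$
Apply $\Pi$ to \eqref{circle} for this $M$, and use Proposition \ref{major} on $\mathfrak M$. Up to an error $O(m^{-1-5\eta})$ in $L^2(\Omega)$, the right side becomes
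$$
 \sum_{q<m^\eta}\ \sum_{\substack{a\bmod q\\(a,q)=1}}e(-am/q)\,\langle\mathcal T_qF,F\rangle\int_{|\beta|\leq m^{3\eta-1}}(1-iM\beta/2)^{-k}e(-m\beta)\,d\beta.
$$
By Lemma \ref{decay}, completing the sum and the integral costs $O(m^{-1-3\eta})$. By \eqref{gamma} and Fourier inversion, the complete integral is
$$
 \frac{(4\pi)^k}{\Gamma(k)}\,m^{k-1}M^{-k}e^{-4\pi m/M}\asymp m^{-1}.
$$
Dividing by this quantity, we obtain
\begin{equation}\label{L2}
 \|\Pi D_m-\SSS_F(m)\|_2\ll m^{-3\eta}.
\end{equation}

Since $D_m\geq0$, it follows that $\|D_m\|_1=\|\Pi D_m\|_1\ll1$. The operator $A_\rho$ is fibrewise convolution with a probability density $\chi_\rho$. Translating $\chi_\rho$ by a vector $u$ changes it by $\ll|u|/\rho$ in $L^1$, and the Fej\'er kernel has first absolute moment $\ll L^{-1}\log L$. Therefore
$$
 \|A_\rho D_m-A_\rho\Pi D_m\|_1\leq\|D_m\|_1\,\|\chi_\rho-\Pi\chi_\rho\|_{L^1}\ll\frac{\log L}{\rho L}\ll m^{2\eta-\varepsilon}\log m\ll m^{-\eta}.
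$$
Together with \eqref{L2}, this proves Theorem \ref{main} with $\delta=\eta$.\qed

\section{Restriction to a single abelian variety}
Theorem \ref{main} concerns almost all fibres of $\mathcal X$. Holomorphy allows us to pass to every fibre.

\begin{theorem}\label{fibre}
Let $n\geq n_0$, with $n_0$ as in Corollary \ref{que}, and let $\mathcal K\subset\HH_{n-1}$ be compact.
\begin{enumerate}
 \item For $F\in S_k(\Gamma)$, uniformly for $\tau\in\mathcal K$,
 $$
  \int_{(\R/\Z)^{2n-2}}D_m(\tau,\tau\lambda+\kappa)\,d\lambda\,d\kappa=\SSS_F(m)+o(1)\qquad(m\to\infty).
 $$
 \item Let $k\geq n/2+3$. For all large $m$ and all $\tau\in\mathcal K$, the map that sends $F\in S_k(\Gamma)$ to the theta function $\phi_m(\tau,\cdot\,)$ is injective.
\end{enumerate}
\end{theorem}
\begin{proof}
By the theta decomposition, the integral in 1 equals $(\det y)^{k-1/2}\|\mathbf h_m(\tau)\|^2$, where $\mathbf h_m$ is a holomorphic function with values in a finite-dimensional Hilbert space. The integral is invariant under $\Sp_{2n-2}(\Z)$. By Theorem \ref{main} with $\rho=1$, its difference from $\SSS_F(m)$ tends to $0$ in $L^1$ on every compact set. In particular, the $\mathbf h_m$ are locally bounded in $L^2$. Cauchy's estimates do not depend on the dimension of the target, so the $\mathbf h_m$ and their derivatives are locally uniformly bounded. The differences are thus equicontinuous, and they tend to $0$ uniformly on $\mathcal K$.

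The integral in 1 and $\SSS_F(m)$ are Hermitian forms in $F$ on the finite-dimensional space $S_k(\Gamma)$. By polarization, their difference tends to $0$ uniformly on the unit sphere. By Lemma \ref{positive}, the integral is positive definite for large $m$. This proves 2.
\end{proof}

\begin{thebibliography}{PPSS}
\bibitem[BD]{BD} S.~B\"ocherer and S.~Das, \emph{On fundamental Fourier coefficients of Siegel modular forms}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[BK]{BK} S.~B\"ocherer and W.~Kohnen, \emph{Estimates for Fourier coefficients of Siegel cusp forms}, Math. Ann. 297 (1993).
\bibitem[Co]{Co} M.~Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979.
\bibitem[EZ]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem[EMM]{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
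\bibitem[HS]{HS} R.~Holowinsky and K.~Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. 172 (2010).
\bibitem[JLS]{JLS} J.~J\"a\"asaari, S.~Lester and A.~Saha, \emph{Mass equidistribution for Saito--Kurokawa lifts}, arXiv:2309.13009.
\bibitem[Kl]{Kl} H.~Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge University Press, 1990.
\bibitem[Ko]{Ko} W.~Kohnen, \emph{Jacobi forms and Siegel modular forms: recent results and problems}, Enseign. Math. 39 (1993).
\bibitem[KSe]{KSe} W.~Kohnen and J.~Sengupta, \emph{A Ramanujan--Petersson conjecture for Fourier--Jacobi coefficients of Siegel cusp forms}, Bull. Lond. Math. Soc. 49 (2017).
\bibitem[KSk]{KSk} W.~Kohnen and N.-P.~Skoruppa, \emph{A certain Dirichlet series attached to Siegel modular forms of degree two}, Invent. Math. 95 (1989).
\bibitem[KP]{KP} B.~Kumar and B.~Paul, \emph{Ramanujan--Petersson conjecture for Fourier--Jacobi coefficients of Siegel cusp forms}, Bull. Lond. Math. Soc. 53 (2021).
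\bibitem[Oh]{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).
\bibitem[PPSS]{PPSS} B.~Paul, A.~Pitale, A.~Saha and R.~Schmidt, \emph{An explicit refined Gan--Gross--Prasad identity for Fourier--Jacobi periods of degree 2 Siegel cusp forms}, arXiv:2608.26007.
\bibitem[PSS]{PSS} A.~Pitale, A.~Saha and R.~Schmidt, \emph{Local and global Maass relations (expanded version)}, arXiv preprint, 2014.
\bibitem[Va]{Va} R.~C.~Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.
\bibitem[Ve]{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem[WY]{WY} H.~Wang and S.~Yi, \emph{An unconditional $5/12$ saving for Fourier coefficients of Siegel cusp forms of degree two}, arXiv:2612.27136.
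\bibitem[Ya]{Ya} T.~Yamazaki, \emph{Rankin--Selberg method for Siegel cusp forms}, Nagoya Math. J. 120 (1990).
\bibitem[Zi]{Zi} C.~Ziegler, \emph{Jacobi forms of higher degree}, Abh. Math. Sem. Univ. Hamburg 59 (1989).
\end{thebibliography}

\end{document}
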